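# Worst-Case Switching Is Not Almost Always Periodic: Two Storage Functions and Absolute Stability

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension at most three, the largest growth rate of a continuous-time linear switched system is attained by a periodic signal. For Lur'e systems this gives the criterion of Pyatnitskiy, Rapoport and Barabanov: absolute stability is lost through a periodic motion. We prove that the criterion fails in every order $n\ge6$, on a set of Lur'e systems of positive Lebesgue measure. For general switched systems we obtain the same conclusion in every dimension $n\ge4$, which is sharp. The continuous-time counterpart of Maesumi's almost-everywhere finiteness conjecture is therefore false. The proof compares a forward and a backward storage function. The trajectories along which they agree obey a twist map, and its invariant circles exclude periodic optimal signals.

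## 1 Introduction

A linear switched system is stable under arbitrary switching exactly when its maximal Lyapunov exponent is negative. A basic question is whether a periodic signal attains this exponent. When it does, the stability boundary can be located by searching for periodic motions.

The question comes from the absolute stability problem for Lur'e systems with one time-varying sector nonlinearity. In orders two and three, a periodic solution exists at the critical sector [2, 17]. A three-dimensional Poincaré–Bendixson theory for more general switched systems is developed in [4]. The higher-dimensional question is discussed in the surveys [12, 18]. Special aperiodic examples can be built from tensor products of planar systems with incommensurable periods, a construction used by Morris [14]. Such examples lie in a proper algebraic subset of the parameter space. We know of no earlier counterexample of Lur'e type, and of no family of counterexamples of positive measure.

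In discrete time, the corresponding statement is the finiteness conjecture of Lagarias and Wang [9], disproved by Bousch and Mairesse [3]. The known families of counterexamples are thin [8], and Maesumi [11] conjectured that all counterexamples together form a null set. Partial results for pairs of $2\times2$ matrices are given in [10].

We show that in continuous time the counterexamples have positive measure, even among Lur'e systems. Our starting point is an idea of Zanon [20] for economic model predictive control: take two storage functions, one associated with each direction of time, and locate optimal operation where their difference vanishes. In [20] that set is a steady state. We attach the two functions to the state and to the costate, and design systems for which the optimal set is a torus. The other tools are classical: extremal norms and their duals [1, 16, 19], averaging, invariant manifolds [5, 7] and Moser's twist theorem [15]. The measure estimate adapts an argument of Herman for circle maps [6].

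Section 2 states the result and introduces the storage functions and our family of systems. Section 3 studies the averaged system, and Section 4 returns to the switched one. Section 5 discusses low dimensions and discrete time. Section 6 gives the two examples that complete the proof, and Section 7 concludes.

## 2 Problem Statement

Consider
$$\dot x=A(t)x,\qquad A(t)\in\operatorname{co}\{A_1,\dots,A_m\}\subset\mathbb R^{n\times n},\tag{1}$$
with a measurable *signal* $A(\cdot)$ and transition matrix $\Phi(t,s)$. The maximal Lyapunov exponent is
$$\lambda:=\lim_{t\to\infty}\frac1t\log\sup_{A(\cdot)}\|\Phi(t,0)\|.$$

**Definition 2.1.** A $T$-periodic signal is *optimal* if $\Phi(T,0)$ has spectral radius $e^{\lambda T}$. The system has the *finiteness property* if an optimal periodic signal exists.

For $m=2$ we write $A(t)=A+u(t)B$ with $|u(t)|\le1$. The system is of *Lur'e type* if $B=bc^\top$.

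**Theorem 2.2.**

(i) For all $n\ge4$ and $m\ge2$, the finiteness property fails on a set of tuples $(A_1,\dots,A_m)$ of positive Lebesgue measure.

(ii) For all $n\ge6$, it fails on a set of Lur'e systems $(A,b,c)$ of positive Lebesgue measure.

A norm $V$ is *extremal* if $V(\Phi(t,s)x)\le e^{\lambda(t-s)}V(x)$ for all signals and all $t\ge s$. The forward value function
$$V(x):=\sup_{t\ge0,\ A(\cdot)}e^{-\lambda t}|\Phi(t,0)x|\tag{2}$$
is an extremal norm whenever it is finite. Let $V^*$ be the dual norm. Let the costate solve $\dot p=-A(t)^\top p$ with $p\cdot x=1$, and define
$$S_+:=\log V(x),\qquad S_-:=-\log V^*(p).$$
The inequality
$$S_\pm(t)-S_\pm(s)\le\lambda(t-s),\qquad t\ge s,\tag{3}$$
holds for $S_+$ by propagating $x$ forward, and for $S_-$ by propagating $p$ backward. Thus $S_+$ and $S_-$ are storage functions for the same supply rate. Their gap is nonnegative, because $V(x)V^*(p)\ge p\cdot x$.

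**Definition 2.3.** A solution $(x,p)$ on $\mathbb R$ is a *calibrated pair* if $S_+(t)=S_-(t)=\lambda t+\text{const}$.

**Lemma 2.4.** Let $V$ be an extremal norm. Calibrated pairs exist, and every optimal periodic signal has one. Every calibrated pair satisfies, almost everywhere,
$$p\cdot A(t)x=\max_i\,p\cdot A_ix=\lambda.\tag{4}$$

*Proof.* By submultiplicativity and weak-* compactness of the signals, for each $T$ some signal gives $\Phi(T,-T)$ the induced norm $e^{2\lambda T}$. An optimal periodic signal does so whenever $T$ is a multiple of its period. Choose $x(-T)$ and $p(T)$ with $V(x(-T))=V^*(p(T))=e^{-\lambda T}$ and $p\cdot x=1$. Then (3) gives $S_+\le\lambda t\le S_-$ on $[-T,T]$, so equality holds. A subsequential limit as $T\to\infty$ is calibrated.

For (4), fix $t_0$ and scale so that $V(x(t_0))=V^*(p(t_0))=1$. Differentiating $p(t_0)\cdot e^{\tau A_i}x(t_0)\le e^{\lambda\tau}$ at $\tau=0^+$ gives $p\cdot A_ix\le\lambda$. Moreover, $p(t_0)\cdot x(t)\le e^{\lambda(t-t_0)}$ for all real $t$, with equality at $t_0$. Differentiation gives $p\cdot A(t_0)x=\lambda$ for almost every $t_0$. ∎

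We now describe our systems. Write $\mathbb R^n=\mathbb C^d\times\mathbb R^{n-2d}$ and $x=(z,v)$. The data are:

- an orthogonal action $R_\theta=e^{\theta_1X_1+\theta_2X_2}$ of $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$, which rotates each $z_j$ and fixes $v$;
- a symmetric matrix $\Gamma$ commuting with the action, equal to $0$ on the $z_1$-plane and to the identity on the $v$-space;
- a real-linear map $B_0$ of $\mathbb C^d$, extended by zero on the $v$-space.

Let $\varpi=(\sqrt5-1)/2$. For $\varepsilon>0$, $|\nu|\le1$ and $E=(E_1,E_2)$ with $\|E_i\|<\varepsilon$, consider the pair
$$A=X_1+\varpi X_2+\varepsilon(\nu X_2-\Gamma+E_1),\qquad B=\varepsilon(B_0+E_2).\tag{5}$$
Denote the average over $\theta\in\mathbb T^2$ by $\langle\cdot\rangle$, and set
$$B_\theta:=R_\theta^\top B_0R_\theta,\qquad \bar H(x,p):=\langle|p\cdot B_\theta x|\rangle-p\cdot\Gamma x,\qquad f(x):=\bar H(x,x).$$

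**Assumption 2.5.**

(i) $\bar H(x,p)=\bar H(p,x)$.

(ii) The maximum $\bar\lambda$ of $f$ on the unit sphere is positive. It is attained exactly on one free orbit $\mathcal T=\{R_\theta x_*\}$, and it is nondegenerate transversally to $\mathcal T$.

(iii) Let $\sigma_*(\theta):=x_*\cdot B_\theta x_*$. Its derivative in the direction $(1,\varpi)$ is nonzero on its zero set. In the coordinates $\theta_1\in\mathbb R$ and $\varphi=\theta_2-\varpi\theta_1\in\mathbb R/2\pi\mathbb Z$, this zero set is a union of graphs over $\varphi$. At least one of them, $\theta_1=\tau(\varphi)$, is not constant.

(iv) No proper nonzero real subspace of $\mathbb C^d$ is invariant under $B_0$ and all $R_\theta$.

By (iii), the zero set of $\theta\mapsto p\cdot B_\theta x$ depends smoothly on $(x,p)$ near $(x_*,x_*)$. Hence $\bar H$ is smooth there, and the nondegeneracy in (ii) is meaningful. Assumption 2.5 is in force throughout Sections 3 and 4, and is verified for two examples in Section 6.

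## 3 The Averaged System

For measurable $w:\mathbb T^2\to[-1,1]$, let $M_w:=\langle wB_\theta\rangle-\Gamma$. These matrices form a compact convex set $\mathcal M$, and $\bar H(x,p)=\max_{M\in\mathcal M}p\cdot Mx$.

Put $\theta(t)=t(1,\varpi+\varepsilon\nu)$. In the slow time $s=\varepsilon t$, the vector $R_{\theta(t)}^\top x$ solves a linear equation with matrix $uB_{\theta(t)}-\Gamma+O(\varepsilon)$. We use two consequences of equidistribution.

**(A1)** As $\varepsilon\to0$, for arbitrary signals, every weak-* limit of these matrices takes values in $\mathcal M$. Indeed, for any matrix $Q$, the mean of $|\operatorname{tr}(QB_{\theta(t)})|$ over a slow time interval tends to $\langle|\operatorname{tr}(QB_\theta)|\rangle$, which is the support function of $\mathcal M+\Gamma$.

**(A2)** For continuous $w$, the signal $u(t)=w(\theta(t))$ gives the constant limit $M_w$.

In both cases the transition matrices converge locally uniformly in $s$.

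### 3.1 The Optimal Torus

Let $M_*$ correspond to $w=\operatorname{sign}\sigma_*$, and let $P_*$ be its symmetric part. Set $G:=\bar H-\bar\lambda\,p\cdot x$ and write
$$x=x_*+y_1+y_2,\qquad p=x_*+y_1-y_2.$$

**Lemma 3.1.** The largest eigenvalue of $P_*$ is $\bar\lambda$, it is simple, and $M_*x_*=\bar\lambda x_*$. Moreover,
$$G=\tfrac12y_1\cdot K_1y_1+\tfrac12y_2\cdot K_2y_2+O(|y|^3),\qquad K_1x_*=K_2x_*=0.$$
On $x_*^\perp$, the matrix $K_2$ is positive definite, and $K_1$ is negative semidefinite with kernel $T_{x_*}\mathcal T$.

*Proof.* For unit vectors, $x\cdot P_*x\le f(x)\le\bar\lambda$. Equality holds exactly when $x=R_\theta x_*$ and translation by $\theta$ preserves $\operatorname{sign}\sigma_*$. If the eigenvalue were multiple, these translations would form a nondiscrete closed subgroup of $\mathbb T^2$. It would contain a one-parameter subgroup, so every component of the zero set of $\sigma_*$ would be straight. This contradicts Assumption 2.5(iii).

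By Assumption 2.5(i), $G$ is even in $y_2$. For $y_2=0$ it equals $f(x)-\bar\lambda|x|^2$. Thus $(x_*,x_*)$ is a critical point and the mixed second derivatives vanish. The equation $\partial_pG=0$ reads $M_*x_*=\bar\lambda x_*$. Homogeneity gives $K_ix_*=0$, and Assumption 2.5(ii) gives the claim on $K_1$.

Finally, $G\ge p\cdot(M_*-\bar\lambda)x$. Set $y_1=0$ and average this inequality over $\pm y_2$. We obtain $G\ge y_2\cdot(\bar\lambda-P_*)y_2$, which proves the claim on $K_2$. ∎

Normalizing $(x,p)$ to $(x/|x|,|x|p)$ places it in
$$\mathcal P:=\{|x|=1,\ p\cdot x=1\}\cong T^*S^{n-1},\qquad \alpha:=p\cdot dx.$$
The normalized state and costate equations are Hamiltonian for $d\alpha$. Near $\mathcal T$, choose coordinates $(\theta,\xi)$ on the sphere in which the action translates $\theta$ and $\mathcal T=\{\xi=0\}$. Write
$$\alpha=\mu\cdot d\theta+\eta\cdot d\xi,\qquad \mu_j=p\cdot X_jx.$$
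The torus $\hat{\mathcal T}:=\{(x,x):x\in\mathcal T\}$ is given by $\xi=0$, $\mu=0$, $\eta=0$. Since $\bar H$ does not depend on $\theta$, its flow conserves $\mu$.

**Lemma 3.2.** For small $\mu$, the $(\xi,\eta)$-equations of $\bar H$ have a hyperbolic equilibrium, depending smoothly on $\mu$ and equal to $0$ for $\mu=0$. At this equilibrium $\dot\theta=D(\mu)$, where $D(0)=0$ and $D'(0)$ is positive definite.

*Proof.* The functions $G$ and $\bar H$ induce the same flow on $\mathcal P$, which fixes $\hat{\mathcal T}$ pointwise. Its linearization at $(x_*,x_*)$ is
$$\dot y_1=-\tfrac12K_2y_2,\qquad \dot y_2=\tfrac12K_1y_1,\qquad y_1,y_2\in x_*^\perp.$$
On $x_*^\perp$, the matrix $-K_2K_1$ is similar to a positive semidefinite matrix with two-dimensional kernel. Hence zero is an eigenvalue of the linearization of multiplicity four, and all other eigenvalues are real. The variables $(\theta,\mu)$ account for the four zeros. The $(\xi,\eta)$-block is therefore hyperbolic, and the implicit function theorem gives the equilibria.

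Let $(y_1,y_2)$ be tangent to this family in a direction $\mu\ne0$. Put $\delta\theta=D'(0)\mu$ and $X=\delta\theta_1X_1+\delta\theta_2X_2$. The linearized flow gives $-\frac12K_2y_2=Xx_*$. Linearizing $p\cdot X_jx$ gives $\mu_j=-2y_2\cdot X_jx_*$. Therefore $y_2\neq0$, and $\mu\cdot D'(0)\mu=y_2\cdot K_2y_2>0$. ∎

### 3.2 Boundedness and Localization

We first show that the value function (2) does not degenerate as $\varepsilon\to0$.

**Lemma 3.3.** There is $C$ such that $|x|\le V(x)\le C|x|$ for all systems (5) with small $\varepsilon$. On this family, $\lambda$ is Lipschitz in $(A,B)$.

*Proof.* Suppose the upper bound fails. Then there are systems with $\varepsilon_j\to0$, and a bounded sequence $h_j>\lambda_j/\varepsilon_j$, such that
$$C_j:=\sup_{t,u}e^{-\varepsilon_jh_jt}\|\Phi(t,0)\|\to\infty.$$
The matrix $A$ is within $\varepsilon^2$ of a normal matrix with an imaginary eigenvalue, so $\liminf h_j\ge0$. Along a subsequence, the norms
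$$V_j(x):=C_j^{-1}\sup_{t,u}e^{-\varepsilon_jh_jt}|\Phi(t,0)x|$$
converge to a seminorm $V_\infty\ne0$.

Along solutions, $e^{-\varepsilon_jh_jt}V_j(x(t))$ is nonincreasing. For fixed $t\ge0$ this gives $V_\infty(R_{(t,\varpi t)}x)\le V_\infty(x)$, so $V_\infty$ is $\mathbb T^2$-invariant. By (A2), its kernel is invariant under $M_w$ for every continuous $w$. It is then invariant under $M_w-M_0$, and hence under $B_0$.

Splitting the supremum at $t=1/\varepsilon_j$ gives
$$V_j(x)\le\max\Big\{O(C_j^{-1})|x|,\ \sup_u e^{-h_j}V_j\big(\Phi(1/\varepsilon_j,0)x\big)\Big\}.$$
For $x=(0,v)$, the limit is $V_\infty(x)\le e^{-1}V_\infty(x)$. Thus the kernel contains the $v$-space, and by Assumption 2.5(iv) it equals the $v$-space.

It follows that the norms $\max\{V_j(x),|v|\}$ are uniformly equivalent to $|x|$. Where $|v|\ge V_j(x)$, we have $|x|=O(|v|)$, and so
$$\tfrac{d}{dt}|v|\le\varepsilon_j(-1+o(1))|v|\le\varepsilon_jh_j|v|.$$
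Hence $e^{-\varepsilon_jh_jt}\max\{V_j,|v|\}$ is nonincreasing along solutions. This bounds $C_j$, a contradiction.

We have shown that $\|\Phi(t,s)\|\le Ce^{\lambda(t-s)}$. Gronwall's inequality then gives $\lambda(A',B')\le\lambda(A,B)+C(\|A-A'\|+\|B-B'\|)$. ∎

The next lemma is the two-storage step. For the averaged system, $\log|x|$ and $-\log|p|$ are storage functions. We show that a limit of calibrated pairs dissipates neither, and that their gap then vanishes.

**Lemma 3.4.** As $\varepsilon\to0$, we have $\lambda/\varepsilon\to\bar\lambda$, and the distance of normalized calibrated pairs from $\hat{\mathcal T}$ tends to zero. The convergence is uniform in $\nu$, $E$, the pair and time.

*Proof.* Take any sequence of calibrated pairs with $\varepsilon\to0$. After a time shift and a scaling, it suffices to examine $t=0$ with $V(x(0))=1$. Along a subsequence, $\lambda/\varepsilon\to h$, and the norms $V$ converge to a norm $W$. As in Lemma 3.3, $W$ is $\mathbb T^2$-invariant. By (A1), in slow time and the rotating frame, the pairs converge to a solution of
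$$x'=M(s)x,\qquad p'=-M(s)^\top p,\qquad M(s)\in\mathcal M,$$
with $p\cdot x=1$, $W(x)=e^{hs}$ and $W^*(p)=e^{-hs}$.

Since $x\cdot Mx\le\bar\lambda|x|^2$, we have $h\le\bar\lambda$. By (A2) and approximation of $\operatorname{sign}\sigma_*$ by continuous functions, $W(e^{sM_*}x_*)\le e^{hs}W(x_*)$ for $s\geq0$. Lemma 3.1 then gives $h=\bar\lambda$.

Put $\hat x=x/|x|$. The function $\log|x|-\bar\lambda s=-\log W(\hat x)$ is bounded, and its derivative is
$$\hat x\cdot M\hat x-\bar\lambda\le f(\hat x)-\bar\lambda\le0.$$
Hence $\hat x$ approaches $\mathcal T$ along a sequence $s\to+\infty$ and along a sequence $s\to-\infty$. Since $W$ is constant on $\mathcal T$, the two limits of this monotone function coincide. It is therefore constant, so $\hat x\in\mathcal T$ and $\hat x\cdot M\hat x=\bar\lambda$ almost everywhere.

The same argument for $-\log|p|-\bar\lambda s$, with $W^*$ in place of $W$, gives $p\cdot Mp=\bar\lambda|p|^2$. If $\hat x=R_\theta x_*$, the equality for $\hat x$ forces $M=R_\theta M_*R_\theta^\top$. The largest eigenvalue of the symmetric part of this matrix is simple, so $p$ is parallel to $x$. As $p\cdot x=1$, the normalized pair lies on $\hat{\mathcal T}$. ∎

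## 4 The Switched System

From now on $\varepsilon=1/N$, where $N$ is a large Fibonacci number. Then $N\varpi\to0$ modulo $1$.

### 4.1 Reduction to a Twist Map

A function $L(\varphi,\varphi')$, invariant under translation by $(2\pi,2\pi)$ and with $\partial_{12}L<0$, generates a twist map $(\varphi,I)\mapsto(\varphi',I')$ through $I=-\partial_1L$ and $I'=\partial_2L$.

**Proposition 4.1.** Fix $k\ge4$. There are $\delta>0$, $0<\nu_0\le\delta/8\pi$ and a smooth function $L_\infty$ on $[-2\delta,2\delta]$, with $L_\infty'(0)=0$ and $L_\infty''>0$, such that the following holds. For large $N$, every system (5) with $|\nu|\le\nu_0$ has a generating function $L_\nu$ on the strip $\mathcal D=\{|\varphi'-\varphi|\le\delta\}$, and:

(a) Up to additive constants, $L_\nu\to L_\infty(\varphi'-\varphi-2\pi\nu)$ in $C^k$ as $N\to\infty$, uniformly in $\nu$ and $E$. Also up to constants, $\nu\mapsto L_\nu$ is Lipschitz into $C^k$.

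(b) Every orbit $(\varphi_j)$ in $\mathcal D$ comes from a bang-bang solution, with times $t_j$ such that
$$\log\frac{|x(t_j)|}{|x(t_0)|}-\lambda(t_j-t_0)=-\sum_{i=0}^{j-1}L_\nu(\varphi_i,\varphi_{i+1})+O(1),\tag{6}$$
where the last term is bounded in $j$.

(c) Every calibrated pair arises in this way.

*Proof.* **The return map.** Let $\sigma=p\cdot(B_0+E_2)x$. Its derivative along the state and costate equations does not depend on $u$. Near $\hat{\mathcal T}$ and for small $\varepsilon$, this derivative is nonzero on $\{\sigma=0\}$, by Assumption 2.5(iii). The maximum condition in (4) therefore defines a unique flow there, with $u=\operatorname{sign}\sigma$ and transversal switchings.

Treat $h$, close to $\bar\lambda$, as a parameter, and work on the energy level $p\cdot Ax+|p\cdot Bx|=\varepsilon h$. This equation determines $\mu_1=-\varpi\mu_2+O(\varepsilon)$. Take as a section the part of $\{\sigma=0\}$ near the curve $\theta_1=\tau(\varphi)$. It has coordinates $(\varphi,\zeta)$, where $\zeta=(\mu_2,\xi,\eta)$.

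The first return map $F$ is a composition of a fixed number of smooth transition maps between switching surfaces. It is smooth in all variables and parameters, including at $\varepsilon=0$. Let $\ell$ be the integral of $\alpha$ along a return. Each transition follows a Hamiltonian flow within an energy level, so
$$F^*\alpha-\alpha=d\ell.$$
The energy equals $p\cdot\dot x$, which is $\frac{d}{dt}\log|x|$ plus the value of $\alpha$ on the normalized velocity. During a return of duration $T$, therefore, $\log|x|$ increases by $\varepsilon hT-\ell$.

**Averaging.** For $\varepsilon=0$, the variables $(\varphi,\zeta)$ are constant along the flow on the cover $\theta_1\in\mathbb R$. Hence
$$F(\varphi,\zeta)=(\varphi+2\pi\varpi,\zeta)+\varepsilon Y(\varphi,\zeta)+O(\varepsilon^2)$$
in every $C^r$ norm, including derivatives in $(\nu,h)$. Here $Y$ is the integral, along the unperturbed return, of the $(\varphi,\zeta)$-components of the Hamiltonian field of $\nu\mu_2-p\cdot\Gamma x+|p\cdot B_0x|$. These returns sweep out $\mathbb T^2$ once. The mean $\bar Y$ of $Y$ over $\varphi$ is thus $2\pi$ times the field of $\bar H+\nu\mu_2$ on $\{\mu_1=-\varpi\mu_2\}$.

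Since $\varpi$ is Diophantine, Fourier series give a smooth solution $Z$ of
$$Z(\varphi+2\pi\varpi,\zeta)-Z(\varphi,\zeta)=Y-\bar Y.$$
In the coordinates $(\varphi,\zeta)-\varepsilon Z$, the term $Y$ is replaced by $\bar Y$, which does not depend on $\varphi$. Convergence of Euler's scheme and of its variational equations now shows that $F^N$ tends, in every $C^r$ norm near $\{\zeta=0\}$, to the time-one map of $\bar Y$.

By Lemma 3.2, this limit has a normally hyperbolic invariant cylinder. On it, the map is
$$(\varphi,\mu_2)\mapsto(\varphi+2\pi\nu+\Theta(\mu_2),\ \mu_2),$$
where $\Theta(\mu_2)=2\pi\,e\cdot D(\mu_2e)$ and $e=(-\varpi,1)$. In particular, $\Theta(0)=0$ and $\Theta'(0)>0$.

**The cylinder.** We use the persistence theorem [5, 7] in the following form. Suppose maps converge in every $C^r$ norm near a normally hyperbolic invariant cylinder whose tangential derivatives grow subexponentially. Then, for each finite $r$ and on a fixed smaller neighborhood, they have locally invariant cylinders that converge in $C^r$. These cylinders contain every complete orbit staying in that neighborhood. We include $(\nu,h)$ as additional variables with trivial dynamics.

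On the cylinders of $F^N$, write $\alpha=a_1\,d\varphi+a_2\,d\mu_2$. Before the coordinate change,
$$\alpha=(\mu_1+\varpi\mu_2)\,d\theta_1+\mu_2\,d\varphi+\eta\cdot d\xi.$$
Thus $a_1\to\mu_2$, and $a_2$ tends to a function of $\mu_2$ alone. Set $J=\int_0^{\mu_2}a_2\,d\mu_2$ and $I=a_1-\partial_\varphi J$. Then $I\to\mu_2$ and $\alpha=I\,d\varphi+dJ$, so
$$I'\,d\varphi'-I\,d\varphi=dL,\qquad L:=\sum_{i=0}^{N-1}\ell\circ F^i+J-J\circ F^N.$$
Since $\Theta'(0)>0$, we may use $(\varphi,\varphi')$ as coordinates, and $L$ is a generating function. Its limit is determined by $L_\infty'=\Theta^{-1}$.

Finally, set $h=\lambda/\varepsilon$. This tends to $\bar\lambda$ and is Lipschitz in $\nu$, which gives (a). The formula for the increase of $\log|x|$ gives (b). By (4) and Lemma 3.4, a calibrated pair yields a complete orbit of $F^N$ close to $\{\zeta=0\}$. This orbit lies on the cylinder, which gives (c). ∎

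### 4.2 Invariant Circles and Strict Dissipativity

Choose $\beta>0$ so small that
$$\mathcal R:=\{\rho\in[-\pi\nu_0,\pi\nu_0]:\ |j\rho-2\pi l|\ge\beta j^{-3/2}\ \text{ for all } j\ge1,\ l\in\mathbb Z\}$$
has positive measure.

Moser's twist theorem [15] states the following. Consider an exact area-preserving map that is close enough, in a fixed finite number of derivatives, to an integrable twist map. For each such Diophantine $\rho$ in a compact part of the open frequency range, it has an invariant circle
$$\psi\mapsto\big(\psi+a(\psi),\ I_0+a^\sharp(\psi)\big)$$
on which the dynamics is $\psi\mapsto\psi+\rho$. Here $I_0$ is the unperturbed action for $\rho$. The $C^4$ norms of $a$ and $a^\sharp$ tend to zero with the perturbation, uniformly in $\rho$. The required number of derivatives does not depend on $\beta$, and we choose $k$ in Proposition 4.1 accordingly.

Fix a large $N$ and any $E$. For $|\nu|\le\nu_0$ and $\rho\in\mathcal R$, we obtain an invariant graph $\mathcal C$, which we write as $I=\bar I+U'(\varphi)$ with $\bar I$ constant and $U$ periodic. Let $g$ be the lifted circle map on $\mathcal C$, and put $\Delta:=\varphi'-g(\varphi)$.

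The next lemma is the classical minimizing property of invariant graphs (see [13]), written as a strict dissipation inequality.

**Lemma 4.2.** There are a constant $L_0$ and a uniform $\kappa>0$ such that, on $\mathcal D$,
$$\bar L:=L_\nu(\varphi,\varphi')-\bar I\,(\varphi'-\varphi)+U(\varphi)-U(\varphi')\ \ge\ L_0+\kappa\Delta^2,\tag{7}$$
with equality when $\Delta=0$.

*Proof.* Both partial derivatives of $\bar L$ vanish on the curve $\Delta=0$, so $\bar L$ equals a constant $L_0$ there. Consequently,
$$\bar L(\varphi,\varphi')-L_0=\int_{g(\varphi)}^{\varphi'}\int_\varphi^{g^{-1}(t)}\big(-\partial_{12}L_\nu\big)(s,t)\,ds\,dt.$$
The region of integration lies in $\mathcal D$, the integrand is uniformly positive, and $g'$ is close to $1$. ∎

The term containing $\bar I$ is not a difference of storage functions on the circle. We therefore select the parameters for which it vanishes.

**Lemma 4.3.** The set of $\nu$ for which some $\rho\in\mathcal R$ has $\bar I=0$ has positive outer measure.

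*Proof.* Let $\mathsf m$ be the invariant probability measure of $\mathcal C$, viewed on $\mathcal D$ modulo $(2\pi,2\pi)$. Its two marginals on the circle agree, and $\int(\varphi'-\varphi)\,d\mathsf m=\rho$.

Suppose two such circles have the same $\nu$ and $\rho$. Integrate (7) for each against the measure of the other, and add. This gives $\Delta=0$, so the circles coincide. Uniqueness and the uniform $C^4$ bounds imply that $\bar I$ is continuous in $\nu$. It is close to $L_\infty'(\rho-2\pi\nu)$, which has opposite signs at $\nu=\pm\nu_0$. For every $\rho\in\mathcal R$ we can therefore choose $\nu(\rho)$ with $\bar I=0$.

Take $\rho,\tilde\rho\in\mathcal R$, with parameters $\nu=\nu(\rho)$ and $\tilde\nu=\nu(\tilde\rho)$ and measures $\mathsf m,\tilde{\mathsf m}$. Let $g$ and $\Delta$ refer to the first circle, and put $Q=L_\nu-L_{\tilde\nu}$. Applying (7) to both circles gives
$$\kappa\int\Delta^2\,d\tilde{\mathsf m}\le\int L_\nu\,d(\tilde{\mathsf m}-\mathsf m)\le\int Q\,d(\tilde{\mathsf m}-\mathsf m).\tag{8}$$
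Up to a constant, $\|Q\|_{C^4}\le C|\nu-\tilde\nu|$. Fourier series in the coordinate $\psi$ solve
$$Q(\varphi,g(\varphi))=Q_0+\chi(g(\varphi))-\chi(\varphi)$$
with a constant $Q_0$ and a periodic function $\chi$. The $j$-th coefficient of $\chi$ is $O(|\nu-\tilde\nu|\,|j|^{-5/2})$, so $\|\chi\|_{C^1}\le C|\nu-\tilde\nu|$. Hence
$$Q(\varphi,\varphi')=Q_0+\chi(\varphi')-\chi(\varphi)+O(|\nu-\tilde\nu|\,|\Delta|).$$
Substituting this in (8) and using the Cauchy–Schwarz inequality gives $\int|\Delta|\,d\tilde{\mathsf m}\le C|\nu-\tilde\nu|$. Regarding $\psi$ as a function of $\varphi$, we conclude that
$$|\tilde\rho-\rho|=\Big|\int\big(\psi(\varphi')-\psi(g(\varphi))\big)\,d\tilde{\mathsf m}\Big|\le C|\nu-\tilde\nu|.$$
Thus $\mathcal R$ is a Lipschitz image of $\nu(\mathcal R)$, which cannot be a null set. ∎

**Theorem 4.4.** Let $N$ be large, and let $\nu$ be one of the parameters in Lemma 4.3. Then system (5) has a bang-bang solution for which $e^{-\lambda t}|x(t)|$ is bounded above and away from zero. It has no optimal periodic signal.

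*Proof.* By Lemma 3.3 and (6), the partial sums of $L_\nu$ are bounded below along every orbit. Applied to an orbit on $\mathcal C$, this gives $L_0\ge0$.

Along a calibrated pair these sums are also bounded above. Since calibrated pairs exist, (7) gives $L_0=0$. By (6), the orbits on $\mathcal C$ then provide the claimed solutions. Inequality (7) also gives $\sum_j\Delta_j^2<\infty$ along every calibrated pair, so its $F^N$-orbit converges to $\mathcal C$.

Suppose that a periodic signal is optimal. It has a calibrated pair by Lemma 2.4, so it is bang-bang. Every return of $F$ contains the same number of switchings. The return times therefore form a periodic sequence, say of period $q$. The first return time $T$, a continuous function on the section, is then constant along an $F^{Nq}$-orbit that converges to $\mathcal C$. Since $F^{Nq}$ acts minimally on $\mathcal C$, the function $T$ is constant on $\mathcal C$.

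On the other hand, $\bar I=0$ implies that $\mathcal C$ tends to $\{\zeta=0\}$ as $N\to\infty$. Hence $T|_{\mathcal C}$ tends uniformly to
$$2\pi+\tau(\varphi+2\pi\varpi)-\tau(\varphi).$$
This function is not constant, because $\tau$ is not constant and $\varpi$ is irrational. For large $N$ we have a contradiction. ∎

## 5 Relationship With Low Dimensions and Discrete Time

The bound $n\ge4$ in Theorem 2.2(i) is sharp. This follows from the Poincaré–Bendixson argument used in [2, 4, 17], which we recall for completeness.

**Proposition 5.1.** For $n\le3$, every system (1) has the finiteness property.

*Proof.* The exponent of a block triangular system is the largest exponent of its diagonal blocks. We may therefore assume irreducibility, so that an extremal norm exists [1]. After a shift we may also assume $\lambda=0$. If the convex hull contains a singular matrix, a constant signal is optimal. Assume that it does not.

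By Lemma 2.4, the complete solutions on the unit sphere of $V$ form a nonempty compact shift-invariant set. It contains a recurrent solution $x(\cdot)$. If $x(t_1)=x(t_2)$ for some $t_1<t_2$, repeating the signal on $[t_1,t_2]$ proves the claim. Otherwise $x(\cdot)$ is injective, which contradicts recurrence when $n\le2$.

For $n=3$, separation gives a linear functional that increases strictly along all solutions near $x(0)$. Its level plane through $x(0)$ meets the interior of the unit ball, and so cuts the sphere in a closed convex curve. A short arc of this curve around $x(0)$ is crossed in one direction only. By the Jordan curve theorem, the successive crossings of an injective solution move monotonically along the arc. This again contradicts recurrence. ∎

**Remark 5.2.** Our argument does not decide Maesumi's conjecture in discrete time. The twist in Proposition 4.1 comes from the continuous dependence of the switching times on the costate, which is absent when those times are integers.

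## 6 Examples

It suffices to verify Assumption 2.5 on $\mathbb C^d$. The additional coordinates only add $-|v|^2$ to $f$, which preserves a positive nondegenerate maximum.

### 6.1 A Pair in Dimension Four

Let $d=2$, let $\Gamma=0$ on $\mathbb C^2$, and let $R_\theta=\operatorname{diag}(e^{i\theta_2},e^{i(\theta_1-\theta_2)})$. Define the symmetric matrix $B_0$ by
$$x\cdot B_0x=\operatorname{Im}(z_1z_2+\delta_0z_1^2),$$
with small $\delta_0>0$.

Symmetry of $B_0$ gives (i). The only proper nonzero $\mathbb T^2$-invariant subspaces are the two coordinate planes. Since $B_0$ preserves neither, (iv) holds.

For $\delta_0=0$ we have $f=\frac2\pi|z_1||z_2|$, with a nondegenerate maximum on the free orbit $|z_1|=|z_2|$. As $\delta_0\to0$, the function $f$ converges uniformly on the sphere. Near this orbit it converges smoothly, because the zeros of $\sin\theta_1$ are simple. This gives (ii).

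Take $x_*=(r_1,r_2)$ with $r_1,r_2>0$. Then $\sigma_*=r_1r_2\sin\theta_1+\delta_0r_1^2\sin2\theta_2$, which satisfies (iii) for small $\delta_0>0$.

### 6.2 A Lur'e System of Order Six

Let $d=3$ and, with a large $\gamma>0$, set
$$R_\theta=\operatorname{diag}\big(e^{i\theta_1},e^{i\theta_2},e^{-i(2\theta_1+\theta_2)}\big),\qquad\Gamma=\operatorname{diag}(0,0,\gamma).$$
Put $\Sigma(x)=z_1+z_2+z_3$, and define $B_0=b_0c_0^\top$ by
$$c_0\cdot x=\operatorname{Re}\Sigma(x),\qquad b_0\cdot p=2\operatorname{Im}\Sigma(p).$$

Translating $\theta$ by $(\pi/2,\pi/2)$ multiplies all three coordinates by $i$. It therefore exchanges $|p\cdot B_\theta x|$ and $|x\cdot B_\theta p|$, which gives (i).

A $\mathbb T^2$-invariant subspace is a sum of coordinate planes. If it is nonzero and $B_0$-invariant, it contains $b_0$, which has a nonzero component in each plane. This gives (iv).

For (ii), write
$$f=f_0-\gamma|z_3|^2,\qquad f_0(x)=\big\langle|\operatorname{Im}\Sigma(R_\theta x)^2|\big\rangle.$$
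The function $f_0$ is $C^1$ away from the origin, because the trigonometric polynomial inside the absolute value vanishes only on a null set.

Let $\Sigma_0=z_1e^{i\theta_1}+z_2e^{i\theta_2}$. Averaging first over simultaneous translations of $\theta_1$ and $\theta_2$ gives
$$f_0(z_1,z_2,0)=\tfrac2\pi\big(|z_1|^2+|z_2|^2\big).$$
In the derivative with respect to $z_3$, the same averaging retains only the term $\frac{2}{\pi i}\Sigma_0^2/|\Sigma_0|^2$ from the Fourier series of $\operatorname{sign}\operatorname{Im}\Sigma_0^2$ in $\arg\Sigma_0$. At $z_3=0$, this derivative is therefore the linear form
$$z_3\mapsto-\tfrac4\pi\operatorname{Re}(\Omega z_3),\qquad \Omega:=\big\langle\Sigma_0^2\,\bar\Sigma_0^{-1}e^{-i(2\theta_1+\theta_2)}\big\rangle.$$
Let $|z_1|^2+|z_2|^2=1$ and $t=|z_2|^2/|z_1|^2$. Expanding $\bar\Sigma_0^{-1}$ in a geometric series gives
$$|\Omega|^2=\frac{t(2-t)^2}{1+t}\quad(t\le1),\qquad |\Omega|^2=\frac1{t(1+t)}\quad(t\ge1).$$
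This function has a unique maximum, at $t=1/2$, and the maximum is nondegenerate.

For $t<1$, the derivative of $\arg\Sigma_0$ in the direction $(1,\varpi)$ is
$$\varpi+(1-\varpi)\operatorname{Re}\frac{z_1e^{i\theta_1}}{\Sigma_0}>0.$$
Thus the switching curves $\arg\Sigma_0\in\frac\pi2\mathbb Z$ are transversal graphs over $\varphi$. They are not constant when $t>0$. These properties persist for small $z_3$, and $f_0$ is smooth near the orbit $t=1/2$, $z_3=0$.

Since $f_0$ is Lipschitz on the sphere and equals $2/\pi$ there when $z_3=0$, every maximizer of $f$ has $|z_3|=O(1/\gamma)$. Put $z_3=y/\gamma$, and use the direction of $(z_1,z_2)$ as the remaining coordinate on the sphere. As $\gamma\to\infty$,
$$\gamma\big(f-\tfrac2\pi\big)\ \longrightarrow\ -\tfrac4\pi\operatorname{Re}(\Omega y)-|y|^2.$$
The convergence is uniform for bounded $y$, and smooth near $t=1/2$. The limit has a single maximizing orbit, which is free and nondegenerate. Hence (ii) and (iii) hold for large $\gamma$.

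### 6.3 Proof of Theorem 2.2

Fix a large $N$. Within the family (5), the systems having an optimal signal with period in $[1/j,j]$ form a closed set, by weak-* compactness of the signals and continuity of $\lambda$. Failure of the finiteness property is therefore a Borel condition. By Lemma 4.3 and Theorem 4.4, for every $E$ it holds on a set of $\nu$ of positive measure.

For part (ii), use the example of Section 6.2. Let $(E_1,b,c)$ range over a small neighborhood of $(0,b_0,c_0)$, with $E_2=bc^\top-B_0$. By Fubini's theorem, there is a $\nu$ for which the property fails on a set of $(E_1,b,c)$ of positive measure. The map $(E_1,b,c)\mapsto(A,\varepsilon b,c)$ is an affine isomorphism, which proves (ii).

For part (i) with $m=2$, argue in the same way with the example of Section 6.1 and arbitrary small $E$.

For $m>2$, add any matrices within distance $1/(2C)$ of $-\mathrm{Id}$, where $C$ is the constant of Lemma 3.3. Their logarithmic norms with respect to $V$ are at most $-1/2$, whereas $\lambda>0$. By convexity of the logarithmic norm, $\lambda$ is unchanged, and an optimal periodic signal gives the added matrices zero weight almost everywhere. No such signal exists, and Fubini's theorem completes the proof. ∎

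**Corollary 6.1.** For each Lur'e system constructed above, consider
$$\dot x=\big(A-\lambda\,\mathrm{Id}+u(t)\,bc^\top\big)x.$$
It is absolutely stable in every sector $|u|\le K$ with $K<1$. In the critical sector $|u|\le1$ it has a solution that does not tend to zero. Yet every periodic $u$ in that sector gives an exponentially stable system, and there is no nonzero periodic solution.

*Proof.* The shift makes the exponent zero. The claims for $|u|\le1$ follow from Theorem 4.4, since a periodic solution is also generated by a periodic signal. Suppose the exponent were zero in a sector with $K<1$. The construction in Lemma 2.4, restricted to that sector, would give a calibrated pair with $|u|\le K$. But all calibrated pairs are bang-bang. ∎

## 7 Conclusions

Almost every continuous-time linear switched system has a periodic worst-case signal if and only if the dimension is at most three. For Lur'e systems, the periodic-motion criterion for absolute stability fails on a set of positive measure in every order from six on. Comparing the two storage functions confines the optimal trajectories to a cylinder, on which an invariant circle supplies a strict dissipation inequality.

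Lur'e systems of orders four and five are not covered. We also leave open whether the finiteness property can fail on a nonempty open set.

## References

[1] N. E. Barabanov, Absolute characteristic exponent of a class of linear nonstationary systems of differential equations, *Siberian Math. J.* 29 (1988).

[2] N. E. Barabanov, On the Aizerman problem for third-order nonstationary systems, *Differential Equations* 29 (1993).

[3] T. Bousch and J. Mairesse, Asymptotic height optimization for topical IFS, Tetris heaps, and the finiteness conjecture, *J. Amer. Math. Soc.* 15 (2002).

[4] Y. Chitour, M. Gaye and P. Mason, Geometric and asymptotic properties associated with linear switched systems, *J. Differential Equations* 259 (2015).

[5] N. Fenichel, Persistence and smoothness of invariant manifolds for flows, *Indiana Univ. Math. J.* 21 (1971).

[6] M. Herman, Mesure de Lebesgue et nombre de rotation, in *Geometry and Topology*, Lecture Notes in Math. 597, Springer, 1977.

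[7] M. Hirsch, C. Pugh and M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[8] O. Jenkinson and M. Pollicott, Joint spectral radius, Sturmian measures, and the finiteness conjecture, arXiv:1501.03419.

[9] J. C. Lagarias and Y. Wang, The finiteness conjecture for the generalized spectral radius of a set of matrices, *Linear Algebra Appl.* 214 (1995).

[10] P. Laskawiec, Partial classification of spectrum maximizing products for pairs of $2\times2$ matrices, arXiv:2406.16680.

[11] M. Maesumi, Optimal norms and the computation of joint spectral radius of matrices, *Linear Algebra Appl.* 428 (2008).

[12] M. Margaliot, Stability analysis of switched systems using variational principles: an introduction, *Automatica* 42 (2006).

[13] J. N. Mather, Variational construction of orbits of twist diffeomorphisms, *J. Amer. Math. Soc.* 4 (1991).

[14] I. D. Morris, An irreducible linear switching system whose unique Barabanov norm is not strictly convex, *SIAM J. Control Optim.* 62 (2024).

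[15] J. Moser, On invariant curves of area-preserving mappings of an annulus, *Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II* (1962).

[16] E. Plischke and F. Wirth, Duality results for the joint spectral radius and transient behavior, *Linear Algebra Appl.* 428 (2008).

[17] E. S. Pyatnitskiy and L. B. Rapoport, Criteria of asymptotic stability of differential inclusions and periodic motions of time-varying nonlinear control systems, *IEEE Trans. Circuits Syst. I* 43 (1996).

[18] R. Shorten, F. Wirth, O. Mason, K. Wulff and C. King, Stability criteria for switched and hybrid systems, *SIAM Review* 49 (2007).

[19] F. Wirth, The generalized spectral radius and extremal norms, *Linear Algebra Appl.* 342 (2002).

[20] M. Zanon, Rethinking strict dissipativity for economic MPC, arXiv:2603.08535.
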